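\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,shuffle}
\usepackage[hidelinks]{hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\sh}{\shuffle}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title[A lower bound for the dimension of finite multiple zeta values]{An exponential lower bound for the dimension of finite multiple zeta values via block Hankel matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the finite multiple zeta values of weight at most $w$ span a $\QQ$-vector space of dimension at least $\frac1{17}(2^w/w^2)^{1/3}$. A bound of the same order holds on every set of primes of positive upper density. As an application, for all large $w$ divisible by $3$, the dimension in weight $w$ is at least the $0.82$-th power of its conjectural value. We also deduce that values of small depth and products of finite Riemann zeta values span only an exponentially small part of the space.
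\end{abstract}
\maketitle

\section{Introduction}

An index is a tuple $\bk=(k_1,\dots,k_r)$ of positive integers. Its weight is $k_1+\dots+k_r$ and its depth is $r$. For a prime $p$, put
\[
\zeta_p(\bk)\coloneqq\sum_{0<n_1<\dots<n_r<p}\frac1{n_1^{k_1}\cdots n_r^{k_r}},\qquad \zeta_p(\varnothing)\coloneqq1 .
\]
The finite multiple zeta value of index $\bk$ is the element
\[
\zeta^{}_{\calA}(\bk)\coloneqq(\zeta_p(\bk)\bmod p)_p\in\calA\coloneqq\Bigl(\prod_p\FF_p\Bigr)\Big/\Bigl(\bigoplus_p\FF_p\Bigr).
\]
We write $\calZ_{\calA,w}$ for the $\QQ$-span of the values of weight $w$. The harmonic product gives $\calZ_{\calA,w}\calZ_{\calA,w'}\subset\calZ_{\calA,w+w'}$.

According to the conjecture of Kaneko and Zagier \cite{kz}, these values generate an algebra isomorphic to that of real multiple zeta values modulo $\pi^2$. The accompanying dimension conjecture reads
\[
\dim_\QQ\calZ_{\calA,w}=d_{w-3}\quad(w\geq3),\qquad\text{where}\quad\sum_{0\leq w}d_wt^w=\frac1{1-t^2-t^3}.
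\]
The numbers $d_w$ grow like $(1.3247\ldots)^w$. The upper bound $\dim_\QQ\calZ_{\calA,w}\leq d_{w-3}$ is known. For instance, Seki \cite[Theorem A]{se} showed that the values $\zeta^{}_\calA(k_1,\dots,k_r,2,1)$ of weight $w$ with $k_i\in\{2,3\}$ span $\calZ_{\calA,w}$. Many explicit relations are known as well. A recent example is the generating function identity of Maesaka and Ono \cite{mo}, which evaluates families of finite multiple zeta values as polynomials in the elements $Z_\calA(n)\coloneqq(B_{p-n}/n\bmod p)_p$, where $B_m$ is the $m$-th Bernoulli number.

Much less is known about lower bounds. The existence of a nonzero value of positive weight was open until Matsusaka \cite{m} proved that $Z_\calA(3)$ and $Z_\calA(5)$ do not both vanish. Bachmann \cite{b} then proved $Z_\calA(3)\neq0$, and a positive density version of his theorem appears in \cite{nw}. The method of Matsusaka and Bachmann rests on a rational matrix whose rank would drop modulo too many primes if the values in question were zero.

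In this paper, we prove a lower bound that grows exponentially with the weight. For a set $\calP$ of primes, its upper density is
\[
\kappa(\calP)\coloneqq\limsup_{X\to\infty}\frac1X\sum_{p\in\calP,\ p\leq X}\log p .
\]
If $\calP$ is infinite, let $\calA_\calP$ be the quotient of $\calA$ obtained by keeping only the components $p\in\calP$. Let $\delta_\calP(w)$ be the dimension of the image of $\calZ_{\calA,0}+\dots+\calZ_{\calA,w}$ in $\calA_\calP$. Our main result is the following.

\begin{Thm}\label{thm:main}
Let $\calP$ be a set of primes with $\kappa\coloneqq\kappa(\calP)>0$. For every positive integer $w$, we have
\[
\delta_\calP(w)\geq\frac1{17}\left(\frac{\kappa^2\,2^w}{w^2}\right)^{1/3}.
\]
In particular, $\dim_\QQ(\calZ_{\calA,0}+\dots+\calZ_{\calA,w})\geq\frac1{17}2^{w/3}w^{-2/3}$.
\end{Thm}

The base $2^{1/3}=1.2599\ldots$ should be compared with the conjectural base $1.3247\ldots$. The freedom to choose $\calP$ lets us avoid the zero divisors of $\calA$ and pass to a single weight.

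\begin{Thm}\label{thm:weight}
There is a constant $c>0$ such that
\[
\dim_\QQ\calZ_{\calA,w}\geq c\,\frac{2^{w/3}}{w^{5/3}}
\]
for all sufficiently large $w$ divisible by $3$. In particular, for all sufficiently large such $w$,
\[
d_{w-3}^{\,0.82}\leq\dim_\QQ\calZ_{\calA,w}\leq d_{w-3}.
\]
\end{Thm}

A second application shows that evaluations such as those of \cite{mo} can reach only a small part of the space.

\begin{Thm}\label{thm:depth}
Let $\mathcal{Y}_w\subset\calA$ be spanned by the products $Z_\calA(n_1)\cdots Z_\calA(n_m)$ with $n_i\geq2$ and $n_1+\dots+n_m\leq w$, together with the finite multiple zeta values of weight at most $w$ and depth at most $0.06w$. Then
\[
\frac{\dim_\QQ\mathcal{Y}_w}{\dim_\QQ(\calZ_{\calA,0}+\dots+\calZ_{\calA,w})}=O(2^{-w/200}).
\]
\end{Thm}

These results fall short of the dimension conjecture, which would require the exponent $1/3$ to be replaced by $0.4056\ldots$. They do not identify which values are independent, and they imply no transcendence statement.

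Our proof keeps Matsusaka's principle that a pairing defined by a sum of $p$ terms has rank at most $p$ modulo $p$. The difference is that we do not assume that any value vanishes. We expand all values in a basis of their span, of size $\delta$, and place the $\delta$ resulting rational matrices on top of one another. If there are sufficiently many columns, the rows belonging to the basis element $1$ are independent of all the other rows. The fall of rank modulo $p$ is then visible in a single integer matrix. We prove this independence by a Wronskian argument of the kind introduced by Shidlovskii \cite[Chapter 3]{sh}. For real odd zeta values, the elimination of unknown values was used by Fischler, Sprang and Zudilin \cite{fsz}, and Shidlovskii's method was used by Fischler \cite{f} to bound the dimension of their span.

Section \ref{sec:modp} introduces the matrices and bounds their rank modulo $p$. Section \ref{sec:Q} treats their rank over $\QQ$, and Section \ref{sec:main} combines the two to prove Theorem \ref{thm:main}. Theorems \ref{thm:weight} and \ref{thm:depth} are derived in Section \ref{sec:appl}.

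\section{The rank modulo $p$}\label{sec:modp}

Put $\HH^1\coloneqq\QQ+y\QQ\langle x,y\rangle$. We identify the index $(k_1,\dots,k_r)$ with the word $yx^{k_1-1}\cdots yx^{k_r-1}$, write $\varnothing$ for the empty word, and extend functions of indices linearly to $\HH^1$. The length of a word $v$ is denoted by $|v|$. The subspace $\HH^1_{\leq m}$ spanned by the words of length at most $m$ has dimension $2^m$.

For $s\in\{x,y\}$, let $\partial_s$ be the linear endomorphism of $\HH^1$ that deletes the last letter of a word ending in $s$ and sends every other word to $0$. By the recursive definition of the shuffle product $\sh$, both $\partial_x$ and $\partial_y$ are derivations for $\sh$.

Define linear maps $T_j\colon\HH^1\to\HH^1$ by $T_0\coloneqq\mathrm{id}$ and, by induction on the length,
\begin{equation}\label{eq:rec}
jT_j(v)\coloneqq\partial_yv-T_j(\partial_yv)-\sum_{i=0}^{j-1}T_i(\partial_xv)\qquad(j\geq1).
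\end{equation}
In particular, $T_j(\varnothing)=0$ for $j\geq1$. In terms of $T(v)\coloneqq\sum_{0\leq j}T_j(v)u^j$, the recursion becomes
\begin{equation}\label{eq:ode}
\frac{d}{du}T(v)=-\frac{T(\partial_xv)}{1-u}-\frac{T(\partial_yv)}{u}+\frac{\partial_yv}{u(1-u)}.
\end{equation}
Put $\ell_m\coloneqq\lcm(1,\dots,m)$.

\begin{Lem}\label{lem:size}
Let $v\in\HH^1$ be a word and $0\leq j\leq m$. Then $T_j(v)$ is a linear combination of prefixes of $v$. Its coefficients lie in $\ell_m^{-|v|}\ZZ$, and the sum of their absolute values is at most $|v|+1$.
\end{Lem}

\begin{proof}
The cases $j=0$ and $v=\varnothing$ are clear. For $j\geq1$, \eqref{eq:rec} reads
\[
T_j(vx)=-\frac1j\sum_{i=0}^{j-1}T_i(v),\qquad T_j(vy)=\frac1j\bigl(v-T_j(v)\bigr),
\]
and the three assertions follow by induction on the length.
\end{proof}

The multiple polylogarithms
\[
\Li_{\bk}(z)\coloneqq\sum_{0<n_1<\dots<n_r}\frac{z^{n_r}}{n_1^{k_1}\cdots n_r^{k_r}},\qquad\Li_\varnothing(z)\coloneqq1,
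\]
satisfy the shuffle relation $\Li_a\Li_b=\Li_{a\sh b}$ in $\QQ[[z]]$. Their coefficients of degree less than $p$ are $p$-integral. We write $[z^m]f$ for the coefficient of $z^m$ in $f$. The next lemma amounts to expanding a finite multiple polylogarithm at $z=1$. Such expansions go back to Sakugawa and Seki \cite{ss}; compare also \cite[Lemma 2.1]{m}.

\begin{Lem}\label{lem:moment}
For a word $v\in\HH^1$, a prime $p$ and $0\leq j<p$, we have
\[
\zeta_p(T_j(v))\equiv[z^{p-1}]\frac{\Li_v(z)}{(1-z)^{j+1}}\pmod p.
\]
\end{Lem}

\begin{proof}
Let $g_v(z)=\sum_{m=0}^{p-1}c_m(v)z^m$ be the truncation of $\Li_v(z)$, so that $g_v(1)=\zeta_p(v)$. Termwise differentiation gives
\[
zg_{vx}'(z)=g_v(z)\quad(v\neq\varnothing),\qquad(1-z)g_{vy}'(z)=g_v(z)-\zeta_p(v)z^{p-1}.
\]
Write $g_v(1-u)=\sum_{j=0}^{p-1}f_j(v)u^j$. Since $(1-u)^{p-1}\equiv1+u+\dots+u^{p-1}\pmod p$, we obtain, for $1\leq j<p$,
\[
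jf_j(vx)=-\sum_{i=0}^{j-1}f_i(v),\qquad jf_j(vy)\equiv\zeta_p(v)-f_j(v)\pmod p.
\]
Also $f_0(v)=\zeta_p(v)$, and $f_j(\varnothing)=0$ for $j\geq1$. Comparison with \eqref{eq:rec} shows that $f_j(v)\equiv\zeta_p(T_j(v))\pmod p$. On the other hand, for $j<p$,
\[
f_j(v)=\sum_{m=0}^{p-1}(-1)^j\binom mjc_m(v)\equiv\sum_{m=0}^{p-1}\binom{p-1-m+j}{j}c_m(v)\pmod p,
\]
and the last sum is the coefficient in the statement.
\end{proof}

Fix positive integers $A,B$, and put $w\coloneqq A+B$ and $h\coloneqq2^{B-1}$. For a linear form $\lambda\colon\HH^1_{\leq w}\to\QQ$ and a positive integer $n$, define the block Hankel matrix
\[
H_n(\lambda)\coloneqq\Bigl(\lambda\bigl(T_{i+j}(a\sh b)\bigr)\Bigr)_{(b,j),\,(a,i)}.
\]
Here $0\leq i,j<n$, and $a,b$ run over the words of $\HH^1$ with $|a|\leq A$ and $|b|=B$. Thus $H_n(\lambda)$ has $hn$ rows and $2^An$ columns.

\begin{Prop}\label{prop:modp}
For every prime $p>2n$, the matrix $H_n(\zeta_p)$ is $p$-integral, and its rank modulo $p$ is at most $p$.
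\end{Prop}

\begin{proof}
The integrality follows from Lemma \ref{lem:size}. By Lemma \ref{lem:moment} and the shuffle relation, the entry in row $(b,j)$ and column $(a,i)$ is congruent to
\[
\sum_{m=0}^{p-1}\left([z^{m}]\frac{\Li_b(z)}{(1-z)^{j}}\right)\left([z^{p-1-m}]\frac{\Li_a(z)}{(1-z)^{i+1}}\right).
\]
Hence the reduction of $H_n(\zeta_p)$ is a sum of $p$ matrices of rank at most one.
\end{proof}

\section{The rank over $\QQ$}\label{sec:Q}

We keep the integers $A$, $B$, $w$ and $h$. The aim of this section is the following proposition. Apart from their values at the empty word, the linear forms in it are arbitrary.

\begin{Prop}\label{prop:zero}
Let $\lambda_1,\dots,\lambda_\delta\colon\HH^1_{\leq w}\to\QQ$ be linear forms with
\[
\lambda_1(\varnothing)=1,\qquad\lambda_2(\varnothing)=\dots=\lambda_\delta(\varnothing)=0.
\]
Assume that $2^A-1>2^B\delta$ and $n>(2^A+2^B\delta)^2$. Then the $hn$ rows of $H_n(\lambda_1)$ are linearly independent modulo the span of the rows of $H_n(\lambda_2),\dots,H_n(\lambda_\delta)$.
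\end{Prop}

Put $K\coloneqq\QQ(u)$. We need a standard property of unipotent connections, and we include its proof.

\begin{Lem}\label{lem:constant}
Let $E_x,E_y$ be endomorphisms of a finite-dimensional $\QQ$-vector space $U$ that are strictly triangular in a common basis. Put
\[
\nabla\coloneqq\frac d{du}+\frac{E_x}{1-u}+\frac{E_y}{u}.
\]
Then every $\nabla$-stable $K$-subspace $\calN$ of $U\otimes K$ has the form $N\otimes K$, where $N\subset U$ is stable under $E_x$ and $E_y$.
\end{Lem}

\begin{proof}
Let $\nu=\dim_K\calN$, which we may assume positive. Acting as derivations, $E_x$ and $E_y$ are strictly triangular in a common basis of $\bigwedge^\nu U$. We order this basis so that, for $\omega=(\omega_k)_k\in(\bigwedge^\nu U)\otimes K$, the $k$-th coordinate of $\nabla\omega$ is
\[
\omega_k'+\frac{\alpha_k}{1-u}+\frac{\beta_k}u,
\]
where $\alpha_k$ and $\beta_k$ are $\QQ$-linear combinations of the $\omega_i$ with $i<k$.

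Let $\omega$ be the generator of $\bigwedge^\nu\calN$ whose first nonzero coordinate is $1$. Then $\nabla\omega\in K\omega$, and that coordinate shows that $\nabla\omega=0$. If $\omega_i\in\QQ$ for all $i<k$, then $\alpha_k,\beta_k\in\QQ$. The derivative of a rational function has no residues, so $\alpha_k=\beta_k=0$ and $\omega_k\in\QQ$. By induction, all Pl\"ucker coordinates of $\calN$ are constant, and therefore $\calN=N\otimes K$ for some $N\subset U$. For $\eta\in N$, the residues of $\nabla\eta\in N\otimes K$ at $u=1$ and $u=0$ show that $E_x\eta,E_y\eta\in N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
Suppose that rational numbers $c_{l,b,j}$ satisfy
\begin{equation}\label{eq:relation}
\sum_{l=1}^{\delta}\sum_{|b|=B}\sum_{j=0}^{n-1}c_{l,b,j}\,\lambda_l\bigl(T_{i+j}(a\sh b)\bigr)=0\qquad(|a|\leq A,\ 0\leq i<n),
\end{equation}
and that $c_{1,b_0,j_0}\neq0$ for some $(b_0,j_0)$. We derive a contradiction in four steps.

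\emph{Step 1: a differential system.} Put
\[
V\coloneqq\Hom_\QQ(\HH^1_{\leq A},\QQ),\qquad V'\coloneqq(\HH^1_{\leq B})^{\oplus\delta},\qquad U\coloneqq V\oplus V'.
\]
For $Q=(Q_1,\dots,Q_\delta)\in V'$, define $\Lambda(Q)\in V$ by
\[
\Lambda(Q)(a)\coloneqq\sum_{l=1}^\delta\lambda_l\bigl(\partial_y(a\sh Q_l)\bigr).
\]
For $s\in\{x,y\}$, define an endomorphism of $U$ by
\[
E_s(P,Q)\coloneqq\bigl(P\circ\partial_s-\Lambda(Q),\ -\partial_sQ\bigr).
\]
Both $E_x$ and $E_y$ are strictly triangular in the following basis: first the words in the summands of $V'$, by decreasing length, and then the basis of $V$ dual to the words, by increasing length. Let $\nabla$ be as in Lemma \ref{lem:constant}.

Put $L_l(v)\coloneqq\sum_{0\leq j}\lambda_l(T_j(v))u^j$, and extend all linear maps $K$-linearly. Define a $K$-linear map $\pi\colon U\otimes K\to V\otimes\QQ((u))$ and an operator $\nabla_0$ on $V\otimes\QQ((u))$ by
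\begin{align*}
\pi(P,Q)(a)&\coloneqq\sum_{l=1}^\delta L_l(a\sh Q_l)-P(a),\\
(\nabla_0R)(a)&\coloneqq\frac d{du}R(a)+\frac{R(\partial_xa)}{1-u}+\frac{R(\partial_ya)}u .
\end{align*}
Since $\partial_x$ and $\partial_y$ are derivations for $\sh$, equation \eqref{eq:ode} gives
\[
(\nabla_0\pi(P,Q))(a)=\sum_{l=1}^\delta L_l\left(a\sh\Bigl(\frac{dQ_l}{du}-\frac{\partial_xQ_l}{1-u}-\frac{\partial_yQ_l}{u}\Bigr)\right)+\frac{\Lambda(Q)(a)}{u(1-u)}-(\nabla_0P)(a).
\]
As $\frac1{u(1-u)}=\frac1{1-u}+\frac1u$, this says that
\begin{equation}\label{eq:horizontal}
\nabla_0\circ\pi=\pi\circ\nabla.
\end{equation}

\emph{Step 2: the relation as a Pad\'e approximation.} Put $Q_l\coloneqq\sum_{b,j}c_{l,b,j}u^{-j}b$. By \eqref{eq:relation}, the coefficients of $u^0,\dots,u^{n-1}$ in $\sum_lL_l(a\sh Q_l)$ vanish. Let $P(a)$ be the polar part of this Laurent series, and put $\xi\coloneqq(P,Q)$. Then the coordinates of $\xi$ are Laurent polynomials with exponents in $[-n,0]$, and
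\begin{equation}\label{eq:small}
\pi(\xi)\in V\otimes u^n\QQ[[u]].
\end{equation}
By Lemma \ref{lem:constant}, the $K$-span of $\xi,\nabla\xi,\nabla^2\xi,\dots$ equals $N\otimes K$ for a subspace $N\subset U$ stable under $E_x$ and $E_y$. Put
\[
\nu\coloneqq\dim N,\qquad\nu_0\coloneqq\dim(N\cap V),\qquad\nu_1\coloneqq\nu-\nu_0.
\]
Then $\nu_1\leq\dim V'=2^B\delta$.

\emph{Step 3: we have $\nu_0\geq2^A-1$.} The coefficient of $u^{-j_0}$ in $\xi$ belongs to $N$. Write $b_0=s_1\cdots s_B$ and apply $(-1)^BE_{s_1}\cdots E_{s_B}$ to this coefficient. Every word occurring in $Q$ has length $B$, so the result has the form
\[
\bigl(P_1,\ (c_{l,b_0,j_0}\varnothing)_{1\leq l\leq\delta}\bigr)\in N.
\]
Applying $E_x$, we obtain $(P_2,0)\in N$, where
\[
P_2(a)=P_1(\partial_xa)-\sum_{l=1}^\delta c_{l,b_0,j_0}\lambda_l(\partial_ya).
\]
Thus $P_2(\varnothing)=0$, and the assumption on the $\lambda_l(\varnothing)$ gives $P_2(y)=-c_{1,b_0,j_0}\neq0$.

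For each of the $2^A-1$ words $v=t_1\cdots t_m$ in the letters $x,y$ with $0\leq m\leq A-1$, the element
\[
P^v\coloneqq P_2\circ\partial_{t_1}\circ\dots\circ\partial_{t_m}
\]
lies in $N\cap V$. We have $P^v(yv)=P_2(y)\neq0$, whereas $P^v(yv')=0$ if $v'\neq v$ and $|v'|\leq|v|$. Hence the $P^v$ are linearly independent. It follows that
\begin{equation}\label{eq:nu}
\nu_0\geq2^A-1>2^B\delta\geq\nu_1.
\end{equation}

\emph{Step 4: the Wronskian.} Put $\xi_k\coloneqq(u(1-u)\nabla)^k\xi$. If some $\xi_k$ lies in the $K$-span of its predecessors, that span is $\nabla$-stable. Therefore $\xi_0,\dots,\xi_{\nu-1}$ form a basis of $N\otimes K$. Since
\[
u(1-u)\nabla=u(1-u)\frac d{du}+uE_x+(1-u)E_y,
\]
the coordinates of $\xi_k$ are Laurent polynomials with exponents in $[-n,k]$. Extend a basis of $N\cap V$ to a basis of $N$, and let $\Delta$ be the determinant of $\xi_0,\dots,\xi_{\nu-1}$ in this basis. Then $\Delta$ is a nonzero Laurent polynomial with exponents at most $\nu^2$. In particular, $\operatorname{ord}_{u=0}\Delta\leq\nu^2$.

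Choose words $a_1,\dots,a_{\nu_0}$ such that evaluation at them gives coordinates on $N\cap V$. Choose linear forms $\phi_1,\dots,\phi_{\nu_1}$ on $V'$ that give coordinates on the projection of $N$ to $V'$. Consider the $K$-linear map
\[
\Theta\colon N\otimes K\to\QQ((u))^\nu,\qquad
\eta=(\tilde P,\tilde Q)\mapsto\bigl((\pi(\eta)(a_i))_{i\leq\nu_0},\ (\phi_j(\tilde Q))_{j\leq\nu_1}\bigr).
\]
In the chosen basis, its matrix is block triangular, and its two diagonal blocks are constant and invertible. Hence $\det(\Theta\xi_0,\dots,\Theta\xi_{\nu-1})$ is a nonzero constant multiple of $\Delta$.

The operator $u(1-u)\nabla_0$ preserves $V\otimes u^n\QQ[[u]]$. By \eqref{eq:horizontal} and \eqref{eq:small}, the first $\nu_0$ entries of each $\Theta\xi_k$ therefore have order at least $n$ at $u=0$. The other $\nu_1$ entries have order at least $-n$. Together with \eqref{eq:nu}, this yields
\[
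n\leq(\nu_0-\nu_1)n\leq\operatorname{ord}_{u=0}\Delta\leq\nu^2\leq(2^A+2^B\delta)^2,
\]
contrary to the assumption on $n$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Comparing the two ranks gives the following alternative.

\begin{Prop}\label{prop:alt}
Let $\calP$ be a set of primes with $\kappa\coloneqq\kappa(\calP)>0$. Let $A,B$ be positive integers, and put $w\coloneqq A+B$ and $\delta\coloneqq\delta_\calP(w)$. Then
\[
2^A-1\leq2^B\delta\qquad\text{or}\qquad\kappa\,2^B\leq24w\delta.
\]
\end{Prop}

\begin{proof}
Assume that $2^A-1>2^B\delta$. Choose words $v_1=\varnothing,v_2,\dots,v_\delta$ of length at most $w$ whose values form a basis of the image of $\zeta^{}_\calA(\HH^1_{\leq w})$ in $\calA_\calP$. Let $\lambda_l(v)$ be the coordinates of $\zeta^{}_\calA(v)$ in this basis. Then $\lambda_1(\varnothing)=1$ and $\lambda_l(\varnothing)=0$ for $l\geq2$.

Let $q$ be a common denominator of the $\lambda_l(v)$ for the words $v\in\HH^1_{\leq w}$. There is a constant $p_0>q$ such that
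\begin{equation}\label{eq:expand}
\zeta_p(v)\equiv\sum_{l=1}^\delta\zeta_p(v_l)\lambda_l(v)\pmod p
\end{equation}
for all these words and all $p\in\calP$ with $p>p_0$. We keep these data fixed and let $n\to\infty$. In particular, we may assume that $2n>p_0$ and that Proposition \ref{prop:zero} applies.

Put
\[
M_n\coloneqq q\,\ell_{2n}^{\,w}\begin{pmatrix}H_n(\lambda_1)\\ \vdots\\ H_n(\lambda_\delta)\end{pmatrix}.
\]
By Lemma \ref{lem:size}, the entries of $M_n$ are integers of absolute value at most $C\ell_{2n}^{\,w}$, where $C\geq1$ is independent of $n$. Let $r'$ be the rank over $\QQ$ of the last $\delta-1$ blocks taken together. By Proposition \ref{prop:zero}, the rank of $M_n$ is $r=hn+r'$. Choose a nonzero $r\times r$ minor $D_n$. Since $r\leq\delta hn$ and $\log\ell_{2n}=2n+o(n)$ by the prime number theorem, we have
\begin{equation}\label{eq:upper}
\log|D_n|\leq\log r!+r\log(C\ell_{2n}^{\,w})\leq(2w\delta h+o(1))n^2.
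\end{equation}

Now let $p\in\calP$ with $2n<p\leq hn$. The coefficients of $T_{i+j}(a\sh b)$ are $p$-integral, so \eqref{eq:expand} gives
\[
H_n(\lambda_1)\equiv H_n(\zeta_p)-\sum_{l=2}^\delta\zeta_p(v_l)H_n(\lambda_l)\pmod p.
\]
The last $\delta-1$ blocks of $M_n$ have rank at most $r'$ modulo $p$. By Proposition \ref{prop:modp}, the rank of $M_n$ modulo $p$ is therefore at most
\[
p+r'=r-(hn-p).
\]
The same bound holds for the submatrix defining $D_n$, and its Smith normal form shows that $p^{hn-p}$ divides $D_n$.

Let $X\to\infty$ along a sequence on which the upper limit defining $\kappa$ is attained, and take $n\coloneqq\lceil2X/h\rceil$. For $p\leq X$ we have $hn-p\geq X$. Hence
\begin{equation}\label{eq:lower}
\log|D_n|\geq X\sum_{\substack{p\in\calP\\2n<p\leq X}}\log p\geq\left(\frac h2\Bigl(\frac{\kappa h}2-2\Bigr)+o(1)\right)n^2.
\end{equation}
From \eqref{eq:upper} and \eqref{eq:lower} we obtain $\kappa h\leq8w\delta+4\leq12w\delta$. Since $h=2^{B-1}$, this is the second inequality of the proposition.
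\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\delta\coloneqq\delta_\calP(w)\geq1$, and let $B$ be the positive integer with
\[
24w\delta/\kappa<2^B\leq48w\delta/\kappa.
\]
If $B<w$, then Proposition \ref{prop:alt} with $A=w-B$ gives $2^{w-B}\leq2^B\delta+1\leq2^{B+1}\delta$. If $B\geq w$, the inequality $2^{w-B}\leq2^{B+1}\delta$ is trivial. In both cases,
\[
2^w\leq2\delta\cdot4^B\leq\frac{4608\,w^2\delta^3}{\kappa^2}.
\]
Since $4608<17^3$, the theorem follows.
\end{proof}

\section{Values of fixed weight and values of small depth}\label{sec:appl}

For Theorem \ref{thm:weight}, we use two known facts. The first is the formula $\zeta^{}_\calA(1,2)=3Z_\calA(3)$; see Kaneko \cite[Example 7.4]{k}. The second is that the primes $p$ with $B_{p-3}\not\equiv0\pmod p$, that is, the non-Wolstenholme primes, form a set $\calP_0$ of positive upper density \cite{nw}.

\begin{proof}[Proof of Theorem \ref{thm:weight}]
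For $\calP\subset\calP_0$ with $\kappa(\calP)>0$, let $e(\calP)$ be the greatest common divisor of the weights of the indices whose values are invertible in $\calA_\calP$. The index $(1,2)$ is among them, so $e(\calP)$ divides $3$. Fix such a set $\calP$ for which $e\coloneqq e(\calP)$ is minimal.

Products of invertible elements are invertible. Hence there is an integer $m_0$ with the following property: for every multiple $m\geq m_0$ of $e$, some element of $\calZ_{\calA,m}$ is invertible in $\calA_\calP$.

If the weight of $\bk$ is not divisible by $e$, then the minimality of $e$ shows that the set
\[
\{p\in\calP:\zeta_p(\bk)\not\equiv0\bmod p\}
\]
has upper density zero. Let $w>m_0$ be divisible by $3$. Remove from $\calP$ the finitely many such sets for which $\bk$ has weight at most $w$, and call the result $\calP'$. Then $\kappa(\calP')=\kappa(\calP)$.

Let $0\leq k\leq w-m_0$. If $e\nmid k$, the image of $\calZ_{\calA,k}$ in $\calA_{\calP'}$ is zero. If $e\mid k$, multiplication by an invertible element of weight $w-k$ embeds this image into the image of $\calZ_{\calA,w}$. Consequently,
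\[
\delta_{\calP'}(w-m_0)\leq(w+1)\dim_\QQ\calZ_{\calA,w}.
\]
Neither $m_0$ nor $\kappa(\calP')$ depends on $w$, so Theorem \ref{thm:main} gives the first assertion. The second follows from the upper bound of \cite[Theorem A]{se} and the inequality
\[
0.82\log(1.3247\ldots)=0.2305\ldots<0.2310\ldots=\tfrac13\log2.\qedhere
\]
\end{proof}

The result of \cite{nw} serves only to identify the modulus $3$. Indeed, Theorem \ref{thm:main} already implies that some nonempty index has nonzero value on a set of primes of positive upper density. Taking this set as $\calP_0$, the same proof gives the bound for all large multiples of the weight of that index.

\begin{proof}[Proof of Theorem \ref{thm:depth}]
There are $\binom wr$ indices of depth $r$ and weight at most $w$. With $H$ denoting the binary entropy function, we have
\[
\sum_{0\leq r\leq0.06w}\binom wr\leq2^{H(0.06)w}\leq2^{0.328w}.
\]
The number of products in the definition of $\mathcal{Y}_w$ is at most the number of partitions of the integers up to $w$, which is $\exp(O(\sqrt w))$. Thus $\dim_\QQ\mathcal{Y}_w=O(2^{0.328w})$. Since $\frac13-0.328>\frac1{200}$, the assertion follows from Theorem \ref{thm:main}.
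\end{proof}

\begin{thebibliography}{FSZ}
\bibitem[B]{b} H. Bachmann, \emph{There are infinitely many non-Wolstenholme and non-Wieferich primes}, preprint, arXiv:2612.09531.
\bibitem[F]{f} S. Fischler, \emph{Linear independence of odd zeta values using Siegel's lemma}, arXiv:2109.10136.
\bibitem[FSZ]{fsz} S. Fischler, J. Sprang and W. Zudilin, \emph{Many odd zeta values are irrational}, Compos. Math. \textbf{155} (2019), 938--952.
\bibitem[K]{k} M. Kaneko, \emph{An introduction to classical and finite multiple zeta values}, Publ. Math. Besan\c{c}on (2019), no. 1, 103--129.
\bibitem[KZ]{kz} M. Kaneko and D. Zagier, \emph{Finite multiple zeta values}, to appear in the Proceedings of the 17th MSJ-SI Conference on Modular Forms and Multiple Zeta Values.
\bibitem[MO]{mo} T. Maesaka and M. Ono, \emph{A generating function identity for finite and symmetric multiple zeta values via Dougall's bilateral ${}_2H_2$ summation}, preprint, arXiv:2610.17957.
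\bibitem[M]{m} T. Matsusaka, \emph{One of the numbers $Z_\calA(3)$ and $Z_\calA(5)$ is non-zero}, preprint, arXiv:2611.36287.
\bibitem[NW]{nw} \emph{More than one quarter of primes are non-Wolstenholme}, preprint, arXiv:2612.34727.
\bibitem[SS]{ss} K. Sakugawa and S. Seki, \emph{On functional equations of finite multiple polylogarithms}, J. Algebra \textbf{469} (2017), 323--357.
\bibitem[Se]{se} S. Seki, \emph{On Zhao's conjectural basis for finite multiple zeta values}, preprint, arXiv:2611.18536.
\bibitem[Sh]{sh} A. B. Shidlovskii, \emph{Transcendental Numbers}, de Gruyter Studies in Mathematics \textbf{12}, Walter de Gruyter, Berlin, 1989.
\end{thebibliography}
\end{document}
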